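# Finite-action Yang–Mills connections on ALF ends with arbitrary holonomy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite-action Yang–Mills connection on an ALF end has quadratic curvature decay and a unique asymptotic model. The structure group is any compact Lie group, and nothing is assumed about the holonomy at infinity. Instantons on the standard ALF ends are sums of abelian connections up to an error $O(r^{-2})$. This removes the generic holonomy hypothesis from the decay and asymptotic form theorems of Cherkis, Larraín-Hubach and Stern. It also gives the asymptotics of finite-energy Yang–Mills–Higgs fields in dimension three, for every compact group and every type of symmetry breaking.

## 1. Introduction

### Setting

Let $(\Sigma,\gamma)$ be a closed connected oriented surface with area form $\omega$. Let $\pi:N\to\Sigma$ be a principal $\mathbb R/2\pi\mathbb Z$-bundle with generator $T$ and connection form $\eta$, where $d\eta=c\,\omega$ for a constant $c$. Put
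$$Y=[1,\infty)\times\Sigma,\quad g_Y=dr^2+r^2\gamma,\qquad X=[1,\infty)\times N,\quad g_0=g_Y+\eta^2 .$$
Orient $X$ by $dr\wedge\omega\wedge\eta$. We write $s=O'(r^{-p})$ if $|\nabla^k s|=O(r^{-p-k})$ for all $k\ge0$.

An *ALF end* is a manifold $(X,g)$ with $g-g_0=O'(r^{-\tau})$ for some $\tau\in(0,1]$. We call it *standard* if $\Sigma$ is the unit sphere and, for some constants $m_1,m_2$ and $\sigma>1$,
$$g=\Big(1+\frac{m_1}r\Big)g_Y+\Big(1+\frac{m_2}r\Big)\eta^2+O'(r^{-\sigma}).\tag{1.1}$$
Up to scaling, the ends of $\mathbb R^3\times S^1$, multi-Taub–NUT, Euclidean Schwarzschild and Taub-bolt are standard. So is the end of every hyperkähler ALF gravitational instanton, after a double cover in the dihedral case [CC].

### Previous results

The problem is to determine the behaviour at infinity from finiteness of the action alone.

* Cherkis, Larraín-Hubach and Stern [CLS, Theorems A and B] proved quadratic curvature decay for instantons on ALF spaces. On multi-Taub–NUT they proved that instantons are abelian up to $O(r^{-2})$. They assume *generic asymptotic holonomy*: along some ray, the eigenvalues of the fibre holonomy stay uniformly distinct. They note that known instantons violate this assumption, and they leave the general case open.
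* For Yang–Mills–Higgs fields on $\mathbb R^3$, Jaffe and Taubes [JT, IV.10] treated the group $SU(2)$. Fadel [F] extended their results to asymptotically conical 3-manifolds, again for $SU(2)$. For the second-order equations, his curvature decay and convergence theorems require $\Sigma$ to have positive curvature.
* For Bogomolny monopoles on $\mathbb R^3$, quadratic decay was also proved by Jarvis [J], whose work treats groups of higher rank. The expansion of the Higgs field with remainder $O(r^{-2})$ is imposed as a boundary condition in [MS, CN]. Charbonneau and Nagy [CN] describe it as "generally assumed, although not universally proven yet".

In higher dimensions, Vieira [V] has recently obtained improved decay rates starting from an assumption of quadratic decay.

### New results

Let $G$ be a compact Lie group. Let $A$ be a smooth Yang–Mills $G$-connection on an ALF end, with curvature $F\in L^2$.

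**Theorem 1.** $F=O'(r^{-2})$.

Parallel transport along the rays $[1,\infty)\times\{y\}$ identifies the bundle with the pull-back of a bundle on $N$. We call this the radial gauge.

**Theorem 2.** There are a $G$-connection $A_\infty$ on $N$, two $A_\infty$-parallel sections $\kappa,q$ of its adjoint bundle, and $\beta>0$, such that $F_{A_\infty}=\kappa\,\omega$ and, in the radial gauge,
$$A=A_\infty+\frac qr\,\eta+b,\qquad |\nabla^kb|=O\big(r^{-1-k}(\log r)^{-\beta}\big)\quad\text{for all }k\ge0 .$$

**Theorem 3.** Suppose the end is standard and $*F=\varepsilon F$ with $\varepsilon=\pm1$. Then $q=-\varepsilon\kappa$ and $b=O'(r^{-2})$.

If $\Sigma=S^2$ and $G=U(n)$, the model $A_\infty+q\eta/r$ is a direct sum of abelian connections; see (6.4). Theorems 1 and 3 therefore give Theorems A and B of [CLS] with no holonomy hypothesis. Theorems 1 and 2 do not need self-duality either.

**Corollary 4.** Give $Y$ a metric $g_Y+O'(r^{-\tau})$. Let $(A,\Psi)$ be a solution of
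$$d_A^*F_A+[\Psi,d_A\Psi]=0,\qquad d_A^*d_A\Psi=0$$
with compact structure group and $F_A,\,d_A\Psi\in L^2$. Then $F_A$ and $d_A\Psi$ are $O'(r^{-2})$. There are a connection $A_\infty$ on $\Sigma$ and commuting parallel sections $\Psi_\infty,q,\kappa$ with $F_{A_\infty}=\kappa\omega$, such that in the radial gauge
$$A-A_\infty\qquad\text{and}\qquad \Psi-\Psi_\infty-q/r$$
satisfy the bound on $b$ in Theorem 2. If the metric is Euclidean and $F_A=*d_A\Psi$, then $q=-\kappa$ and both differences are $O'(r^{-2})$.

In particular, every finite-energy monopole on $\mathbb R^3$ satisfies the Murray–Singer boundary conditions as stated in [CN, §2].

The logarithm in Theorem 2 is necessary.

**Proposition 5.** There is a finite-action $SU(2)$ Yang–Mills connection on the end of $\mathbb R^3\times S^1$ for which $b$ is not $O'(r^{-1-\delta})$ for any $\delta>0$.

Our proofs use the closed circle fibres. Ends of Kerr type with irrational twist are not covered.

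### Method

The starting point is Mochizuki's treatment of instantons on $T^2\times\mathbb C$ [M]. He shows that the curvature dominates the Dirichlet energy of the fibrewise spectrum, so that the spectrum has a limit at infinity. He then lifts the spectrum to a Higgs field. After grouping eigenvalues by their limits, he shows that the connection is invariant along the fibres up to a rapidly decaying error. Multiple eigenvalues cause no difficulty in this scheme.

We apply it to the holonomy around the circle fibres. The complex-analytic estimates of [M] are not available here, and we replace them by a monotonicity formula (Proposition 8). The formula comes from testing the Yang–Mills equation against a logarithm of the holonomy. Convergence then follows by Simon's method [S], and the rate for instantons follows from a spectral gap on $S^2$.

We embed $G$ in $U(n)$ and regard $A$ as a connection on a Hermitian bundle $\mathcal V$. Unless stated otherwise, norms and integrals on $X$ refer to $g_0$. All estimates are for large $r$, and constants may depend on $A$.

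## 2. Local estimates

Put $\mathcal E(R)=\int_{r\ge R}|F|^2$, so that $\mathcal E(R)\to0$.

We use Uhlenbeck's regularity theorem [U1] in the following form. On a four-dimensional ball of radius $\ell$ with uniformly bounded geometry at scale $\ell$, a Yang–Mills connection of energy at most $\varepsilon_0$ satisfies $|\nabla^kF|\le C_k\ell^{-2-k}$ at the centre.

**Lemma 6.** For large $R$,
$$\sup_{r\ge2R}|\nabla^kF|\le C_k\big(\mathcal E(R)+R^{-1}\big)^{2+k},\tag{2.1}$$
$$\int_{r\ge R}|\nabla F|^2\le C\big(\mathcal E(R/4)+R^{-1}\big)^2\,\mathcal E(R/4).\tag{2.2}$$

*Proof.* Let $r(x)\ge 2R$. Trivialise $N$ over a disc of fixed size about the image of $x$ in $\Sigma$, and unwrap the circle fibres. Near a lift of $x$, this cover has uniformly bounded geometry at scale $r(x)$.

Put $\ell=c_0(\mathcal E(R)+R^{-1})^{-1}$ with $c_0$ small, so that $1\le\ell\le c_0R$ for large $R$. The ball of radius $\ell$ in the cover maps to $\{r\ge R\}$ with multiplicity at most $C\ell$. Its energy is at most $C\ell\,\mathcal E(R)\le Cc_0\le\varepsilon_0$. This proves (2.1).

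The Bochner formula has the form $\nabla^*\nabla F=\mathrm{Rm}*F+F*F$, and $|\mathrm{Rm}|=O(r^{-2})$. For compactly supported $\chi$ it gives
$$\int\chi^2|\nabla F|^2\le C\int\big(|d\chi|^2+\chi^2(r^{-2}+|F|)\big)|F|^2 .$$
Take $\chi=1$ on $\{R\le r\le R'\}$, with support in $\{R/2\le r\le2R'\}$. Apply (2.1) with $k=0$ and let $R'\to\infty$. ∎

## 3. The logarithm of the holonomy

Write $F=B+E\wedge\eta$, where $\iota_TB=0$ and $E_v=F(v,T)$.

Let $U_s=\exp(s\nabla_T)$ be the operator that pulls back sections of $\mathcal V$ by parallel transport along the fibres through time $s$. Then $H=U_{2\pi}$ is a unitary bundle automorphism with $\nabla_TH=0$. For a bundle endomorphism $S$, the operator $U_sSU_{-s}$ is again a bundle endomorphism, and its $s$-derivative is $U_s(\nabla_TS)U_{-s}$.

If $v$ is a $T$-invariant vector field, then $[\nabla_v,\nabla_T]=E_v$. Differentiating $U_s\nabla_vU_{-s}$ in $s$ gives
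$$\nabla_v-U_s\nabla_vU_{-s}=\int_0^sU_{s'}E_vU_{-s'}\,ds',\qquad (\nabla_vH)H^{-1}=\int_0^{2\pi}U_sE_vU_{-s}\,ds.\tag{3.1}$$

**The spectrum converges.** The functions $h_j=\operatorname{tr}H^j$ descend to $Y$. By (3.1) and (2.1), $dh_j$ is bounded and lies in $L^2(Y)$.

By the Poincaré inequality, the means of $h_j$ on consecutive annuli $\{2^i\le r\le2^{i+2}\}$ differ by $O(2^{-i/2})$. They therefore converge to a constant $h_j^\infty$. The Sobolev–Poincaré inequality then shows that the $L^6$ norm of $h_j-h_j^\infty$ on the $i$-th annulus is at most $C\|dh_j\|_{L^2(r\ge2^i)}$, which tends to zero. Since $dh_j$ is bounded, $h_j\to h_j^\infty$ uniformly.

Hence the characteristic polynomial of $H$ converges uniformly at infinity. Let $z_j=e^{2\pi i\lambda_j}$, with $\lambda_j\in[0,1)$, be the distinct roots of the limit. Choose small disjoint discs about the $z_j$, and on the $j$-th disc put $\psi(z)=\frac1{2\pi}\log(z/z_j)$. For large $r$, let $\Pi_j$ be the spectral projection of $H$ for the $j$-th disc, and define
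$$\Phi=\psi(H),\qquad \Lambda=\sum_j i\lambda_j\Pi_j .$$
These are smooth, skew-Hermitian and annihilated by $\nabla_T$. Moreover $\Phi\to0$ uniformly at infinity.

**Lemma 7.** Put $\Xi=E-d_A\Phi$. On each fibre $\Gamma$,
$$\sup_\Gamma|d_A\Phi|\le C\int_\Gamma|E|,\qquad \sup_\Gamma|\Xi|\le C\int_\Gamma\big(|\nabla F|+r^{-1}|F|\big).\tag{3.2}$$

*Proof.* Both forms vanish on $T$. Let $v$ be horizontal, $T$-invariant and of unit length along $\Gamma$. Using fixed contours about the $z_j$,
$$\nabla_v\Phi=\frac1{2\pi i}\oint\psi(z)\,(z-H)^{-1}(\nabla_vH)(z-H)^{-1}dz .$$
The resolvents are uniformly bounded, so (3.1) gives the first estimate.

Put $\delta=\int_\Gamma|\nabla_TE_v|$. Then $|U_sE_vU_{-s}-E_v|\le\delta$ for $0\le s\le2\pi$. Hence $|[H,E_v]|\le\delta$ and $\nabla_vH=2\pi E_vH+O(\delta)$. Commuting $E_v$ past a resolvent gives
$$\nabla_v\Phi=2\pi E_vH\psi'(H)+O(\delta)=E_v+O(\delta).$$
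Finally, $\nabla_Tv=\nabla_vT$ and $|\nabla T|=O(r^{-1})$, so $|\nabla_TE_v|\le C(|\nabla F|+r^{-1}|F|)$. ∎

Since $\Phi\to0$, the Cauchy–Schwarz inequality along a ray gives
$$|\Phi(s,y)|^2\le s^{-1}\int_s^\infty|\nabla_{\partial_r}\Phi|^2r^2\,dr .$$
Integrating over $N$, with the metric $\gamma+\eta^2$, we obtain
$$s\int_N|\Phi(s,\cdot)|^2\le D(s):=\int_{r\ge s}|d_A\Phi|^2\le C\,\mathcal E(s).\tag{3.3}$$
It will be essential that the first inequality has constant $1$.

## 4. Monotonicity and the proof of Theorem 1

Fix a smooth nondecreasing function $\chi_1$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Put $\chi(r)=\chi_1(r/R)$ and
$$M(R)=R\int\chi|F|^2,\qquad \mathrm{Err}(R)=\big(R^{-\tau}+\mathcal E(R/4)\big)\,\mathcal E(R/4).$$

**Proposition 8.** $M'(R)\le C\,\mathrm{Err}(R)$ for large $R$.

*Proof.* We use two variations of $A$.

*Step 1: dilating the base.* The stress-energy tensor $\langle\iota_iF,\iota_jF\rangle-\frac12|F|^2g_{ij}$, formed with $g$, is divergence-free (see [P]). Pair it with the Lie derivative $L_Zg$, where $Z=\chi r\partial_r$. This is legitimate because cutting $Z$ off at radius $R'$ creates an error $O(\mathcal E(R'))$. We have
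$$\tfrac12L_Zg=\chi\,g_Y+r\chi'\,dr^2+O(r^{-\tau}),$$
and the trace of $\langle\iota_iF,\iota_jF\rangle$ over the three horizontal directions is $2|F|^2-|E|^2$. Therefore
$$\int\chi\big(\tfrac12|F|^2-|E|^2\big)+\int r\chi'\big(|\iota_{\partial_r}F|^2-\tfrac12|F|^2\big)=O\big(R^{-\tau}\mathcal E(R)\big).$$
Since $M'(R)=\int(\chi-r\chi')|F|^2$, this says
$$M'(R)=2\int\chi|E|^2-2\int r\chi'|\iota_{\partial_r}F|^2+O(\mathrm{Err}).\tag{4.1}$$

*Step 2: rescaling $\Phi$.* Test $d_A^*F=0$ against $\zeta=\chi\Phi\eta$. We have
$$d_A\zeta=(\chi'\Phi\,dr+\chi\,d_A\Phi)\wedge\eta+c\chi\Phi\,\omega .$$
By (3.3), the first term has $L^2$ norm $O(\mathcal E(R)^{1/2})$. Since $|\omega|=r^{-2}$, the second has norm $O(R^{-1}\mathcal E(R)^{1/2})$. By (3.3) again, cutting $\zeta$ off at radius $R'$ creates an error $O(\mathcal E(R'))$. Writing $E_r=E_{\partial_r}$, we get
$$\int\chi\langle E,d_A\Phi\rangle=-\int\chi'\langle E_r,\Phi\rangle+O\big(R^{-\tau}\mathcal E(R)\big).$$
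By (3.3),
$$\int\frac{\chi'}r|\Phi|^2\le\int_R^{2R}\chi'(s)D(s)\,ds=\int\chi|d_A\Phi|^2 .$$
The inequality $2|E_r||\Phi|\le r|E_r|^2+r^{-1}|\Phi|^2$ now gives
$$\int\chi\langle E,d_A\Phi\rangle\le\frac12\int r\chi'|E_r|^2+\frac12\int\chi|d_A\Phi|^2+O(\mathrm{Err}).$$

By (3.2) and (2.2),
$$\|\Xi\|_{L^2(r\ge R)}\le C\big(\mathcal E(R/4)+R^{-1}\big)\,\mathcal E(R/4)^{1/2}.$$
So replacing $d_A\Phi$ by $E$ on both sides costs $O(\mathrm{Err})$. We conclude that
$$\int\chi|E|^2\le\int r\chi'|E_r|^2+O(\mathrm{Err}).\tag{4.2}$$
Since $|E_r|\le|\iota_{\partial_r}F|$, the proposition follows from (4.1) and (4.2). ∎

**Proof of Theorem 1.** We have $\mathcal E(2R)\le M(R)/R$. Fix a large $R_0$ and put $M^*(R)=\max_{[R_0,R]}M$. Then $\mathcal E(s/4)\le8M^*(s)/s$ for $s\ge8R_0$. Proposition 8 and Gronwall's inequality give
$$M^*(R)\le C\exp\Big(C\int_{8R_0}^R\big(s^{-\tau}+\mathcal E(s/4)\big)\frac{ds}s\Big).$$
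Since $\mathcal E\to0$, the integral is $o(\log R)$. Hence $\mathcal E(R)=O(R^{-1/2})$. The integral is then bounded, so $\mathcal E(R)=O(R^{-1})$. Now apply (2.1). ∎

## 5. Reduction to three dimensions

Put $t=\log r$. Write $s=O_c(h)$ if $s$ and all its covariant derivatives are $O(h)$ for the cylindrical metric $dt^2+\gamma+\eta^2$. We use the same notation on $Y$. Changing the connection by an $O_c(1)$ form does not change these classes. The symbol $O_c(r^{-\infty})$ means $O_c(r^{-p})$ for every $p$.

Cylindrical derivatives are generated by $r\partial_r$, $T$ and the horizontal lifts of vector fields on $\Sigma$. Below, $v$ denotes one of these fields. They are $T$-invariant, and they and $rT$ are all $O'(r)$. So Theorem 1 gives
$$F=O_c(1),\qquad \nabla_T^kE_v=O_c(r^{-1-k})\quad(k\ge0).\tag{5.1}$$
In particular, the cylinder has local gauges in which the connection form is uniformly bounded with all derivatives. The usual interpolation inequalities therefore hold. If $s=O_c(1)$, then on each slice, and on each cylinder of unit length,
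$$\sup|\nabla^ks|\le C_{k,\delta}\|s\|_{L^2}^{1-\delta}\qquad(0<\delta<1).\tag{5.2}$$

**Proposition 9.** For large $r$, the image of $\Pi_j$ is the pull-back of a Hermitian bundle $W_j$ on $Y$. The section $\Phi$ descends to $W=\bigoplus W_j$ and is $O_c(r^{-1})$. There is a block-diagonal unitary connection $a$ on $W$ such that
$$A=\pi^*a+(\Lambda+\Phi)\eta+O_c(r^{-\infty}).\tag{5.3}$$

*Proof.* By (3.1), (5.1) and induction on the number of derivatives, conjugation by $U_s$ preserves each class $O_c(r^{-p})$, uniformly for $0\le s\le2\pi$. Hence $H$, $\Phi$, $\Pi_j$ and $\Xi$ are $O_c(1)$.

By (3.2), $|d_A\Phi|=O(r^{-2})$. Thus $\Phi$ and $\nabla_v\Phi$ are $O(r^{-1})$. Together with (5.1) and the identity $\nabla_T\nabla_v\Phi=-[E_v,\Phi]$, this gives $\nabla_T^k\Xi_v=O(r^{-1-k})$.

Put $A'=A-\Phi\eta$. On endomorphisms, $\nabla'_T=\nabla_T-\operatorname{ad}\Phi$, and the two terms commute. So
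$$(\nabla'_T)^k\Xi_v=O(r^{-1-k}).\tag{5.4}$$
The connection $A'$ has $F'(v,T)=\Xi_v$ and $H'=He^{-2\pi\Phi}=\sum z_j\Pi_j$. Formula (3.1) for $A'$ reads
$$(\nabla_v'H')H'^{-1}=\int_0^{2\pi}U'_s\,\Xi_v\,U'_{-s}\,ds.\tag{5.5}$$

The $z_j$ are constants, so the diagonal blocks of the left side vanish. On a fibre $\Gamma$, an endomorphism annihilated by $\nabla'_T$ commutes with $H'$ and so is block diagonal. Therefore (5.5) shows that $\Xi_v$ is $L^2(\Gamma)$-orthogonal to $\ker\nabla'_T$.

The eigenvalues of $\nabla_T'$ on endomorphisms lie in the fixed discrete set $\bigcup_{j,l}i(\lambda_j-\lambda_l+\mathbb Z)$. Hence (5.4) gives $\|\Xi_v\|_{L^2(\Gamma)}=O(r^{-1-k})$ for every $k$. By (5.2), $\Xi=O_c(r^{-\infty})$.

It follows from $d_A\Phi=E-\Xi$ that $\Phi=O_c(r^{-1})$. Each $\Pi_j$ is a fixed polynomial in $H'$, so (5.5) also gives $\nabla'\Pi_j=O_c(r^{-\infty})$.

Now consider the block-diagonal connection
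$$\nabla''=\sum_j\Pi_j\circ\nabla'\circ\Pi_j-\Lambda\eta .$$
It differs from $A-(\Lambda+\Phi)\eta$ by $O_c(r^{-\infty})$, and it satisfies $\iota_TF''=O_c(r^{-\infty})$. Its fibre holonomy is $H'e^{-2\pi\Lambda}=1$. So $U''_s$ defines a circle action on each $\operatorname{im}\Pi_j$ that covers the action on $X$ and fixes $\Phi$. Let $W_j$ be the quotient.

The average of $\nabla''$ under this action is a pull-back $\pi^*a$. By the first formula in (3.1), applied to $\nabla''$, averaging changes the connection by $O_c(r^{-\infty})$. ∎

The main term of (5.3) has curvature
$$\hat B+d_a\Phi\wedge\eta,\qquad \hat B=F_a+c(\Lambda+\Phi)\omega,\tag{5.6}$$
which is $O'(r^{-2})$. From now on all endomorphisms of $W$ are block diagonal, so $\Lambda$ is central and parallel.

## 6. Proof of Theorem 2

### The reduced equation

Apply the Yang–Mills operator of $g_0$ to the main term of (5.3). The horizontal and vertical components of the result are
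$$d_a^*\hat B+[\Phi,d_a\Phi]\qquad\text{and}\qquad d_a^*d_a\Phi+c\langle\hat B,\omega\rangle .$$
Both are $O'(r^{-3-\tau})$, because $A$ is Yang–Mills for $g$. Since $d^*\omega=0$ and $\omega=O'(r^{-2})$ on $Y$, we obtain
$$d_a^*F_a+[\Phi,d_a\Phi]=O'(r^{-3-\tau}),\qquad d_a^*d_a\Phi=O'(r^{-3-\tau}).$$

Put $a$ in radial gauge and set $\varphi=r\Phi$. Then $u(t)=(a(t),\varphi(t))$ is a path of pairs on $\Sigma$. Dots denote $t$-derivatives and $\|\cdot\|$ denotes the $L^2(\Sigma)$ norm. The quantities $F_{a(t)}$, $\varphi$ and $\dot u$ are $O_c(1)$. The tangential part of the first equation, together with the second equation, becomes
$$\ddot u-\dot u=\nabla I(u)+O_c(e^{-\tau t}),\qquad I(a,\varphi)=\frac12\int_\Sigma|F_a|^2+|d_a\varphi|^2 .\tag{6.1}$$

We use the Łojasiewicz–Simon inequality for $I$ [FM, §1.3]. It says that each smooth critical point $u_*$ has a $C^\infty$ neighbourhood on which
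$$|I(u)-I(u_*)|^\vartheta\le C\|\nabla I(u)\|$$
for some $\vartheta\in(\frac12,1)$.

### Convergence

The bounded function $J=I(u)-\frac12\|\dot u\|^2$ satisfies $\dot J=-\|\dot u\|^2+O(e^{-\tau t})$. Hence $\int^\infty\|\dot u\|^2dt<\infty$, and $J$ has a limit $I_\infty$. By (5.2), $\dot u\to0$ with all derivatives. Thus $\nabla I(u)\to0$ and $I(u)\to I_\infty$.

By Uhlenbeck compactness [U2], the path is precompact in $C^\infty$ modulo gauge. Its limit set is compact and consists of critical points with value $I_\infty$. Cover this set by finitely many Łojasiewicz neighbourhoods. By gauge invariance there is a single $\vartheta\in(\frac12,1)$ such that
$$|I(u(t))-I_\infty|^\vartheta\le C\|\nabla I(u(t))\|\quad\text{for large }t.\tag{6.2}$$

We now use a Lyapunov function of the kind introduced in [HJ]. The Hessian of $I$ is a sum of squares plus zeroth-order terms with coefficients $F_a$ and $d_a\varphi$. So $\operatorname{Hess}I(\dot u,\dot u)\ge-C\|\dot u\|^2$, and (6.1) gives
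$$\frac d{dt}\langle\nabla I,\dot u\rangle\ge\tfrac12\|\nabla I\|^2-C\|\dot u\|^2-Ce^{-\tau t}.$$
Put
$$\mathcal H=J-I_\infty-\delta_0\langle\nabla I,\dot u\rangle+Ke^{-\tau t},\qquad Q=\big(\|\dot u\|^2+\|\nabla I\|^2+e^{-\tau t}\big)^{1/2}.$$
For $\delta_0$ small and $K$ large, $\dot{\mathcal H}\le-Q^2/C$. Since $\mathcal H\to0$, it is positive. By (6.2), $\mathcal H^\vartheta\le CQ$. Therefore
$$\dot{\mathcal H}\le-\mathcal H^{2\vartheta}/C,\qquad Q\le-C\frac d{dt}\mathcal H^{1-\vartheta}.$$
The first inequality gives $\mathcal H=O(t^{-1/(2\vartheta-1)})$. The second then gives $\int_t^\infty\|\dot u\|=O(t^{-2\beta})$, where $2\beta=(1-\vartheta)/(2\vartheta-1)$.

For derivatives along $\Sigma$, (5.2) and Hölder's inequality give
$$\int_t^{2t}\sup_\Sigma|\nabla^k\dot u|\le C_{k,\delta}\,t^{\delta-2\beta(1-\delta)}.$$
Take $\delta$ small and sum over dyadic intervals. By induction on $k$, the path $u(t)$ converges in every $C^k(\Sigma)$, at the rate $O(t^{-3\beta/2})$, to a critical point $(a_\infty,q)$. Applying (5.2) once more,
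$$u-(a_\infty,q)=O_c(t^{-\beta}).\tag{6.3}$$

### The limit

At the critical point, $d_{a_\infty}^*d_{a_\infty}q=0$, so $q$ is parallel. The other equation then says that $*F_{a_\infty}$ is parallel. Put
$$A_\infty=\pi^*a_\infty+\Lambda\eta,\qquad \kappa=*F_{a_\infty}+c\Lambda .$$
Then $F_{A_\infty}=\kappa\omega$, and both $\kappa$ and $q$ are $A_\infty$-parallel. By (5.3),
$$b=\pi^*(a-a_\infty)+r^{-1}(\varphi-q)\eta+O_c(r^{-\infty}).$$
The first two terms are invariant under $A_\infty$-parallel transport along the fibres. Hence (6.3) gives the stated bounds on $\nabla^kb$.

The $dr$-component of $A$ in this gauge is $O_c(r^{-\infty})$. Solving the parallel transport equation from infinity removes it by a gauge transformation $1+O_c(r^{-\infty})$. We are then in the radial gauge of $A$, in which the $G$-structure is independent of $r$. So $A_\infty=\lim A|_{\{r\}\times N}$ is a $G$-connection, and $q=\lim r(A-A_\infty)(T)$ is a section of its adjoint bundle. ∎

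### The model over the sphere

Let $\Sigma=S^2$. The holonomy group of $a_\infty$ is connected, and by the Ambrose–Singer theorem its Lie algebra is spanned by $*F_{a_\infty}$. The parallel sections $*F_{a_\infty}$, $q$ and $\Lambda$ commute. A common eigenbasis at one point therefore splits $W$ into parallel line bundles. Repeating the $\lambda_j$ according to multiplicity, we get
$$A=\bigoplus_{j=1}^n\Big(\pi^*a_j+i\big(\lambda_j+\tfrac{q_j}r\big)\eta\Big)+b,\tag{6.4}$$
where $a_j$ is a constant curvature connection on a line bundle of some degree $d_j$.

On multi-Taub–NUT with potential $V=1+k/2r+O'(r^{-2})$, we have $c=-k/2$. For anti-self-dual $A$, Theorem 3 gives $q_j=-(d_j+k\lambda_j)/2$. Thus
$$\lambda_j+q_j/r=V^{-1}(\lambda_j-d_j/2r)+O'(r^{-2}),$$
which is the form in [CLS, Theorem B], up to the sign convention for $\lambda_j$.

## 7. Proof of Theorem 3

### A first-order equation

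We may assume $1<\sigma\le3/2$. Put
$$\rho=\Big(\frac{1+m_1/r}{1+m_2/r}\Big)^{1/2}=1+\frac{\rho_1}r+O'(r^{-2}).$$
By (1.1) and (5.6), the equation $*F=\varepsilon F$ gives
$$F_a+c(\Lambda+\Phi)\omega=\varepsilon\rho*_Yd_a\Phi+O'(r^{-2-\sigma}).\tag{7.1}$$
Define $\xi$ by $\Phi=\varepsilon p(r)\xi$, where $p=r^{-1}-\frac12(\varepsilon c+\rho_1)r^{-2}$. This choice ensures that $\varepsilon cp-\rho r^2p'=1+O'(r^{-2})$.

In the rest of this section, $*$ and $d=d_{a(t)}$ act on the unit sphere. We have $*_Ydr=r^2\omega$, and $*_Y\alpha=-dr\wedge*\alpha$ for tangential 1-forms $\alpha$. So (7.1) becomes
$$\rho rp\,(\dot\xi,\dot a)=w+O_c(e^{-\sigma t}),\tag{7.2}$$
where $\rho rp=1+O_c(e^{-t})$ and
$$w=(f,\alpha),\qquad f=\xi+*F_{a(t)}+c\Lambda,\qquad\alpha=-*d\xi .$$
By Section 6, $w\to0$ with all derivatives.

Put $S=\operatorname{ad}\xi$, a skew-adjoint operator. The derivative of $w$ with respect to $(\xi,a)$ is the symmetric operator
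$$L(f_1,\alpha_1)=\big(f_1+*d\alpha_1,\ -*(df_1-S\alpha_1)\big).$$
Since $*\alpha=d\xi$, we also have the exact identity
$$d^*\alpha=-[*F_{a(t)},\xi]=Sf.\tag{7.3}$$

### The spectral gap

The next lemma is suggested by Kronheimer's Hopf lift of monopoles [K], under which $L$ corresponds to the curl operator on $S^3$.

**Lemma 10.** $\|Lw\|^2\ge(1-C\|w\|_\infty)\|w\|^2$.

*Proof.* Let $\mathcal R$ denote any quantity bounded by $C\|w\|_\infty\|w\|^2$. We have $d(Sf)=S\,df+[*\alpha,f]$. So (7.3) gives
$$\langle df,S\alpha\rangle=-\langle Sf,d^*\alpha\rangle+\mathcal R=-\|d^*\alpha\|^2+\mathcal R.$$
Put $Z=df+S\alpha$. Using $\langle f,*d\alpha\rangle=\langle df,*\alpha\rangle$, we obtain
$$\|Lw\|^2=\|f\|^2+\|d\alpha\|^2+2\langle df,*\alpha\rangle+\|Z\|^2+4\|d^*\alpha\|^2+\mathcal R.\tag{7.4}$$

The Weitzenböck formula on the unit sphere is
$$\|d\alpha\|^2+\|d^*\alpha\|^2=\|\nabla\alpha\|^2+\|\alpha\|^2+\langle[*F_{a(t)},*\alpha],\alpha\rangle .$$
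Since $*F_{a(t)}=f-\xi-c\Lambda$, the last term equals $\langle S\alpha,*\alpha\rangle+\mathcal R$. Also $|\nabla\alpha|^2\ge\frac12(|d\alpha|^2+|d^*\alpha|^2)$. Hence
$$\|d\alpha\|^2+\|d^*\alpha\|^2\ge2\|\alpha\|^2+2\langle S\alpha,*\alpha\rangle+\mathcal R.$$
Substituting in (7.4),
$$\|Lw\|^2\ge\|f\|^2+2\|\alpha\|^2+2\langle Z,*\alpha\rangle+\|Z\|^2+\mathcal R=\|w\|^2+\|Z+*\alpha\|^2+\mathcal R.\qquad∎$$

### Decay of $w$

Suppose that $(\dot\xi,\dot a)=w+O_c(e^{-st})$ for some $s>0$. Then
$$\dot w=Lw+O_c(e^{-st}),\qquad\ddot w=L^2w+\dot Lw+O_c(e^{-st}),\tag{7.5}$$
where $\dot L$ is a zeroth-order operator of size $O(|w|+e^{-st})$.

Put $y=\|w\|$. Where $y>0$ we have $y\ddot y\ge\langle\ddot w,w\rangle$, so Lemma 10 gives
$$\ddot y\ge(1-C\|w\|_\infty)\,y-Ce^{-st}.\tag{7.6}$$

By (7.2) we may first take $s=1$. For large $t$, this gives $\ddot y\ge0.9\,y-Ce^{-t}$. Since $y\to0$, the maximum principle yields $y\le Ke^{-0.9t}$ for a large constant $K$. By (5.2), $w=O_c(e^{-3t/4})$.

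Returning to (7.2), we may now take $s=\sigma$. Then (7.6) gives $\ddot y\ge y-Ce^{-\sigma t}$. Compare $y$ with $Ke^{-t}-K'e^{-\sigma t}$, where $K'(\sigma^2-1)\ge C$. Choose $K$ so that this function is positive and exceeds $y$ at the initial time. The maximum principle gives $y=O(e^{-t})$.

Equation (7.3) and the first equation of (7.5) determine the exterior derivative and the divergence of the 1-form $f\,dt+*\alpha$ on the cylinder. Each is linear in $w$ with $O_c(1)$ coefficients, up to an error $O_c(e^{-\sigma t})$. Interior elliptic estimates therefore give $w=O_c(e^{-t})$.

By (7.2), $(\dot\xi,\dot a)=O_c(e^{-t})$. Since $f\to0$, the limit of $\xi$ is $-\kappa$. Integrating from infinity, and using $\varphi=\varepsilon rp\,\xi$, we get
$$a-a_\infty=O_c(r^{-1}),\qquad \varphi+\varepsilon\kappa=O_c(r^{-1}).$$
So $q=-\varepsilon\kappa$, and the formula for $b$ in Section 6 gives $b=O'(r^{-2})$. ∎

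## 8. Yang–Mills–Higgs fields and the logarithmic example

**Proof of Corollary 4.** The connection $\mathbb A=A+\Psi\,d\theta$ on $Y\times S^1$ is Yang–Mills. Its curvature $F_A+d_A\Psi\wedge d\theta$ lies in $L^2$, so Theorems 1 and 2 apply.

The radial gauge is independent of $\theta$. Hence so are the limit $\mathbb A_\infty=A_\infty+\Psi_\infty d\theta$ and the sections $q,\kappa$. The identity $F_{\mathbb A_\infty}=\kappa\omega$ says that $F_{A_\infty}=\kappa\omega$ and that $\Psi_\infty$ is parallel. Since $q$ and $\kappa$ are $\mathbb A_\infty$-parallel, they are $A_\infty$-parallel and commute with $\Psi_\infty$. They commute with each other because a parallel section commutes with the curvature.

Finally, $F_A=*d_A\Psi$ is the case $\varepsilon=1$ of Theorem 3. ∎

**Proof of Proposition 5.** We use the spherically symmetric $SU(2)$ ansatz on the exterior of a ball in $\mathbb R^3$:
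$$A_i^a=\epsilon_{aij}\frac{x_j}{r^2}(1-K),\qquad\Psi^a=\frac{x_a}{r^2}(1+h).$$
In the variable $t=\log r$, the Yang–Mills–Higgs equations [PS] are
$$\ddot K-\dot K=K(K^2+2h+h^2),\qquad\ddot h-\dot h=2(1+h)K^2 .$$
The linearisation at the origin has eigenvalues $0,0,1,1$. A centre manifold, of any desired finite smoothness, is a graph over $(K,h)$. The flow on it is
$$\dot K=-2Kh+O(|(K,h)|^3),\qquad\dot h=-2K^2+O(|(K,h)|^3).$$

Substitute $K=zh$ and divide the vector field by $h$. This gives
$$z'=2z^3-2z+O(h),\qquad h'=-2z^2h+O(h^2).$$
The point $(z,h)=(1,0)$ is a saddle with eigenvalues $4$ and $-2$. Its stable manifold is transverse to $\{h=0\}$.

On the branch with $h>0$ we have $z\to1$ and $\dot h\sim-2h^2$. So $K\sim h\sim1/(2t)$. For this solution $F_A$ and $d_A\Psi$ are $O(r^{-2})$, so the energy is finite.

The tangential part of $d_A\Psi$ has norm proportional to $K(1+h)/r^2$, which is comparable to $1/(r^2\log r)$. If the remainder $b$ of $A+\Psi\,d\theta$ were $O'(r^{-1-\delta})$, this tangential part would be $O(r^{-2-\delta})$. That is a contradiction. ∎
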